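\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\E{{\mathbb E}}
\renewcommand\Pr{{\mathbb P}}
\newcommand\Var{\operatorname{Var}}
\newcommand\one{\mathbf{1}}
\newcommand\oD{\overline{\Delta}}

\begin{document}
\title{The Janson inequalities for arbitrary events}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Janson inequalities bound the lower tail of the number of events that hold
using only two parameters, the mean $\mu$ and the sum $\Delta$ of the probabilities of dependent pairs.
Riordan and Warnke showed that they apply to all up-sets. For events that are not monotone,
Suen's inequality and its refinements involve a third parameter,
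the maximum weighted degree of a dependency graph. We show that neither monotonicity nor this
parameter is needed: the Janson inequalities hold for any events with any dependency graph,
once $\Delta$ is multiplied by an absolute constant. We also show that the bound $\exp(-\mu+\Delta/2)$
is false in this generality, so some such constant is unavoidable.
\end{abstract}

Let $A_1,\ldots,A_n$ be events in some probability space, and let $G$ be a \emph{dependency graph}
for them, i.e., a graph on $[n]=\{1,\ldots,n\}$ such that, for all disjoint $S,S'\subseteq[n]$,
\begin{equation}\label{dep}
 \hbox{no edge joins $S$ to $S'$} \implies \{A_i\}_{i\in S}\hbox{ is independent of }\{A_i\}_{i\in S'}.
\end{equation}
In the usual example each $A_i$ is determined, in an arbitrary way, by some set of coordinates
of a product space, and two events are joined when these sets meet.
Another example is the setting of Riordan and Warnke~\cite{RW}, where the $A_i$ belong to a family
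of positively correlated events closed under unions and intersections.
There one may join just the dependent pairs: \eqref{dep} follows by applying the first observation in their proof twice.

Write $i\sim j$ if $ij$ is an edge of $G$, let $I_i$ be the indicator function of $A_i$, and put
\[
 X=\sum_i I_i, \qquad \mu=\E(X), \qquad \Delta_i=\sum_{j\sim i}\Pr(A_i\cap A_j), \qquad \Delta=\sum_i\Delta_i.
\]
Thus, as in~\cite{RW}, every edge contributes to $\Delta$ twice, and there are no diagonal terms.
Let $\phi(x)=(1+x)\log(1+x)-x$ for $x>-1$, and let $\phi(-1)=1$.

\begin{theorem}\label{th1}
There is an absolute constant $C$ such that, for any events with any dependency graph,
\begin{equation}\label{i1}
 \Pr(X=0) \le \prod_{i=1}^n\min\bigl\{1,\ 1-\Pr(A_i)+C\Delta_i\bigr\} \le \exp(-\mu+C\Delta)
\end{equation}
and, whenever $0<t\le\mu$,
\begin{equation}\label{i2}
 \Pr(X\le\mu-t) \le \exp\left(-\frac{\phi(-t/\mu)\mu^2}{\mu+5C\Delta}\right).
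\end{equation}
\end{theorem}

The constant multiplies only $\Delta$, so when $\Delta=o(\mu)$ the exponents are asymptotically those
of the Poisson distribution. Our proof gives $C=e^{19}$, and Remark~\ref{r:ex} shows that $C=1/2$ is not possible.
For the sub-Gaussian form of the inequality we obtain a much smaller constant, and the summands
need not be indicators. We write $i\simeq j$ if $i=j$ or $i\sim j$.

\begin{theorem}\label{th2}
Let $Y_1,\ldots,Y_n$ be non-negative random variables with finite variances and with a dependency graph, defined as in \eqref{dep}.
Put $X=\sum_iY_i$, $\mu=\E(X)$ and $\oD=\sum_i\sum_{j\simeq i}\E(Y_iY_j)$. Then for $0<t\le\mu$ we have
\begin{equation}\label{i3}
 \Pr(X\le\mu-t)\le\exp\left(-\frac{t^2}{8\oD}\right).
\end{equation}
If $\sum_{j\simeq i}\E(Y_iY_j)\le\Lambda\E(Y_i)$ for every $i$, then also
\begin{equation}\label{i4}
 \Pr(X\le\mu-t)\le\exp\left(-\Bigl(1-6(t\Lambda/\oD)^{1/3}\Bigr)\frac{t^2}{2\oD}\right).
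\end{equation}
\end{theorem}

For principal up-sets in a product space, Janson, {\L}uczak and Ruci\'nski~\cite{JLR_ineq} proved that
$\Pr(X=0)\le\exp(-\mu+\Delta/2)$, Boppana and Spencer~\cite{BS} gave a product form, and Janson~\cite{Janson}
proved \eqref{i2} with $\Delta$ in place of $5C\Delta$. Riordan and Warnke~\cite{RW} extended these results
to all up-sets. Each of these proofs rests on positive correlation.
In its absence the standard tool is Suen's inequality~\cite{Suen}, as sharpened by Spencer~\cite{Spencer}
and Janson~\cite{JansonSuen}. With $\delta=\max_i\sum_{j\sim i}\Pr(A_j)$, Theorems~2 and~3 of~\cite{JansonSuen} read
\[
 \log\Pr(X=0)\le-\mu+\frac{\Delta}{2}e^{2\delta}
 \hbox{\quad and\quad}
 \log\Pr(X=0)\le-\min\left\{\frac{\mu^2}{4\Delta},\frac{\mu}{6\delta},\frac\mu2\right\},
\]
and the lower tail bound given there involves $\delta$ in a similar way.
The question whether $\delta$ is really needed goes back to~\cite{JansonSuen}; see also~\cite[Section~2.3]{JLR_book}.
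Theorem~\ref{th1} and Remark~\ref{r:ex} show that the factor $e^{2\delta}$ can be replaced by an absolute constant,
but not by~$1$. In a product space where each $Y_i$ depends on at most $r$ coordinates, Marton's
transportation inequality~\cite{Marton} gives \eqref{i3} with $2r$ in place of~$8$.

Both of our proofs start from the fact that variances are non-negative, which forces the weighted degrees
in $G$ to be small on average. This allows us to discard the events of large degree, and that is enough for Theorem~\ref{th2}.
For Theorem~\ref{th1} it is not enough, since these events may carry a constant fraction of $\mu$.
However, an event that is almost disjoint from many others becomes exponentially more likely
when they are conditioned to fail. (When $\Delta=0$ this is familiar from Shearer's extremal example
for the Local Lemma~\cite{Shearer}.) We shall thin each event of large degree by a matching exponential factor.
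This cancels the exponential in Suen's error term, and leaves enough of the event for it to make its full contribution.

\begin{proof}[Proof of Theorem~\ref{th1}]
Let $C=e^{19}$, and write $p_i=\Pr(A_i)$, $p_{ij}=\Pr(A_i\cap A_j)$ and $a_i=p_i-C\Delta_i$.
The second inequality in \eqref{i1} is immediate. For the first, we may assume that every $a_i<1$, since otherwise $\Pr(X=0)=0$.
We use only the events indexed by $V=\{i:a_i>0\}$, leaving the numbers $\Delta_i$ unchanged.
For $i\in V$ and $S\subseteq V$ let
\[
 N_i=\{j\in V:j\sim i\}, \qquad w_i=-\log(1-a_i), \qquad w(S)=\sum_{i\in S}w_i.
\]
Our aim is to show that $\Pr(X=0)\le e^{-w(V)}$.

Give $\mathbb{R}^V$ the inner product $\langle f,g\rangle=\sum_iw_if_ig_i$, and define a self-adjoint operator $T$
by $(Tf)_i=\sum_{j\in N_i}w_jf_j$. We claim that
\begin{equation}\label{norm}
 \|Tf\|\le\|f\| \hbox{\quad for all }f\in\mathbb{R}^V.
\end{equation}
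Indeed, non-adjacent events are independent, so for any $u\in\mathbb{R}^V$,
\[
 0\le\Var\Bigl(\sum_iu_iI_i\Bigr)=\sum_iu_i^2p_i(1-p_i)+\sum_i\sum_{j\in N_i}u_iu_j(p_{ij}-p_ip_j).
\]
Since $u_iu_j\le(u_i^2+u_j^2)/2$, this gives
\begin{equation}\label{var}
 \sum_i\sum_{j\in N_i}u_iu_jp_ip_j\le\sum_iu_i^2\bigl(p_i(1-p_i)+\Delta_i\bigr).
\end{equation}
As $a_i\le p_i-\Delta_i$ we have $a_i(p_i+\Delta_i)\le p_i^2$, and hence
\[
 w_i\le\frac{a_i}{1-a_i}\le\frac{p_i^2}{p_i(1-p_i)+\Delta_i}.
\]
So \eqref{var} with $u_i=w_if_i/p_i$ shows that $\langle f,Tf\rangle\le\|f\|^2$.
The entries of $T$ are non-negative, so $|\langle f,Tf\rangle|\le\langle|f|,T|f|\rangle\le\|f\|^2$, and \eqref{norm} follows.
Taking $f=\one_{\{i\}}$ in \eqref{norm} we see in particular that
\begin{equation}\label{star}
 w_i\,w(N_i)\le1 \hbox{\quad for all }i\in V.
\end{equation}

Next we choose a set $L$ of events of low degree and a set $H$ of events of high degree.
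Let $L_0$ be a set maximizing $2w(S)-\frac12\langle\one_S,T\one_S\rangle$ over $S\subseteq V$, and let $H_0=V\setminus L_0$.
Since neither deleting nor adding one element increases this quantity,
\begin{equation}\label{split}
 w(N_i\cap L_0)\le2\hbox{ for }i\in L_0 \hbox{\quad and\quad} w(N_i\cap L_0)\ge2\hbox{ for }i\in H_0.
\end{equation}
Define $v\in\mathbb{R}^V$ by $v_i=1$ for $i\in H_0$ and $v_i=w(N_i\cap H_0)$ for $i\in L_0$. By \eqref{norm},
\[
 \|Tv\|^2\le\|v\|^2\le w(H_0)+\|T\one_{H_0}\|^2\le2w(H_0).
\]
Let
\[
 R=\{i\in V:(Tv)_i>5/2\} \hbox{\quad and\quad} R'=\{i\in H_0:w(N_i\cap R\cap L_0)>1\}.
\]
Then $w(R)\le\frac4{25}\|Tv\|^2\le w(H_0)/3$, and $w(R')\le\|T\one_{R\cap L_0}\|^2\le w(R\cap L_0)$.
Setting $L=L_0\setminus R$ and $H=H_0\setminus(R\cup R')$, we thus have
\begin{equation}\label{mass}
 w(L)+2w(H)\ge w(L_0)+2w(H_0)-3w(R)\ge w(V).
\end{equation}
Let $d_i=w(N_i\cap L)$. From \eqref{star}, \eqref{split} and the definition of $R'$,
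\begin{equation}\label{LH}
 d_i\le2\hbox{ for }i\in L, \hbox{\quad while\quad} d_i\ge1\hbox{ and }w_i\le1/2\hbox{ for }i\in H.
\end{equation}

We now thin the events in $H$. Let $z_i=1$ for $i\in L$ and $z_i=e^{1-d_i}\le1$ for $i\in H$.
For each $i\in L\cup H$ toss a coin that lands heads with probability $z_i$, independently of everything else,
and let $B_i$ be the event that $A_i$ holds and this coin lands heads. The events $B_i$ still satisfy \eqref{dep}.
For $U\subseteq L\cup H$ let $Q(U)$ be the probability that no $B_i$ with $i\in U$ holds, and let
\[
 \Phi(U)=w(U\cap L)+2\sum_{j\in U\cap H}w_j\exp\bigl(-w((N_j\cap L)\setminus U)\bigr).
\]
Clearly $\Pr(X=0)\le Q(L\cup H)$, and $\Phi(L\cup H)\ge w(V)$ by \eqref{mass}. So it is enough to prove that
\begin{equation}\label{aim}
 Q(U)\le e^{-\Phi(U)} \hbox{\quad for all }U\subseteq L\cup H.
\end{equation}

We need one estimate for $\Phi$ and one for $Q$. Deleting an element $i\in H$ from $U$ decreases $\Phi(U)$ by at most $2w_i=2w_iv_i$.
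Deleting an element $i\in L$ decreases it by at most $w_i+2(1-e^{-w_i})w(N_i\cap H)\le w_i+2w_iv_i$.
Hence, for any $S\subseteq V$,
\begin{equation}\label{lip}
 \Phi(U)-\Phi(U\setminus S)\le\sigma(S), \hbox{\quad where\quad} \sigma(S)=w(S\cap L)+2\sum_{i\in S}w_iv_i.
\end{equation}
If $i\in L\cup H$ then $i\notin R$, so
\begin{equation}\label{sigma}
 \sigma(S)\le w(S\cap L)+5\hbox{ for all }S\subseteq N_i, \hbox{\quad and\quad} z_ie^{\sigma(N_i)}\le z_ie^{d_i+5}\le e^7.
\end{equation}
The estimate for $Q$ is a Bonferroni inequality of the kind used in~\cite{Spencer,JansonSuen}.
Let $i\in W\subseteq L\cup H$, and write $W-i$ for $W\setminus\{i\}$. Then $Q(W-i)-Q(W)$ is the probability that $B_i$ is the only
event indexed by $W$ to hold. If $B_i$ holds and no event indexed by $(W-i)\setminus N_i$ does, then either $B_i$ is
the only one, or for some $l\in W\cap N_i$ the event $B_i\cap B_l$ holds and no event indexed by $W\setminus(N_i\cup N_l)$ does.
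Note that $N_i\cup N_l$ contains both $i$ and $l$. Using \eqref{dep} we obtain
\begin{equation}\label{step}
 \frac{Q(W-i)-Q(W)}{z_i}\ge p_iQ\bigl((W-i)\setminus N_i\bigr)-\sum_{l\in W\cap N_i}p_{il}\,z_lQ\bigl(W\setminus(N_i\cup N_l)\bigr).
\end{equation}

We prove \eqref{aim} by induction on $|U|$, the case $U=\emptyset$ being trivial.
Given $U\ne\emptyset$, pick $j\in U$, choosing $j\in H$ if possible. Let
\[
 q=Q(U-j), \qquad S^*=N_j\cap L\cap U, \qquad g=w(S^*).
\]
Since $Q(U)\le q$, we may assume that $q>e^{-\Phi(U)}$. Then by the induction hypothesis, \eqref{lip} and \eqref{sigma},
whenever $S\subseteq V$ and $l\in S\cap U$ we have
\begin{equation}\label{err}
 z_lQ\bigl(U\setminus(S\cup N_l)\bigr)\le z_le^{-\Phi(U)+\sigma(S)+\sigma(N_l)}\le qe^{\sigma(S)+7}.
\end{equation}
Apply \eqref{step} with $W=U$ and $i=j$, and bound the terms of the sum using \eqref{err} with $S=N_j\cap U$,
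for which $\sigma(S)\le g+5$. This gives
\begin{equation}\label{last}
 q-Q(U)\ge z_j\Bigl(p_jQ\bigl((U-j)\setminus N_j\bigr)-e^{g+12}\Delta_jq\Bigr).
\end{equation}

Suppose first that $j\in L$, so that $U\subseteq L$ and $\Phi(U)=\Phi(U-j)+w_j$.
Here $z_j=1$, $g\le2$ and $Q((U-j)\setminus N_j)\ge q$, so \eqref{last} gives $q-Q(U)\ge a_jq$.
Thus $Q(U)\le e^{-w_j}q$, and \eqref{aim} follows from the induction hypothesis for $U-j$.

Suppose now that $j\in H$. We claim that
\begin{equation}\label{boost}
 Q\bigl((U-j)\setminus S\bigr)\ge qe^{w(S)} \hbox{\quad for all }S\subseteq S^*.
\end{equation}
This is true for $S=\emptyset$. Suppose that it holds for $S$, let $i\in S^*\setminus S$, and put $W=(U-j)\setminus S$.
By \eqref{sigma} we have $\sigma(S)\le w(S)+5$ and, since $i\in L$, also $\sigma(N_i)\le7$.
As $j\in N_i$, for each $l\in W\cap N_i$ it follows from \eqref{err} that
\begin{align*}
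 z_lQ\bigl(W\setminus(N_i\cup N_l)\bigr)&=z_lQ\bigl(U\setminus(S\cup N_i\cup N_l)\bigr)\\
 &\le qe^{w(S)+19}\le CQ(W)\le CQ(W-i).
\end{align*}
Since $z_i=1$ and $Q((W-i)\setminus N_i)\ge Q(W-i)$, inequality \eqref{step} now gives
\[
 Q(W-i)-Q(W)\ge(p_i-C\Delta_i)Q(W-i),
\]
i.e., $Q(W-i)\ge e^{w_i}Q(W)$. So \eqref{boost} holds for $S\cup\{i\}$, and the claim follows.

By \eqref{boost} we have $Q((U-j)\setminus N_j)\ge Q((U-j)\setminus S^*)\ge qe^g$.
Also, $w_j\le1/2$ implies $a_j\ge w_j(1-w_j/2)\ge3w_j/4$, so $ea_j\ge2w_j$. Hence \eqref{last} gives
\[
 q-Q(U)\ge z_je^ga_jq=ea_je^{g-d_j}q\ge2w_je^{g-d_j}q=\bigl(\Phi(U)-\Phi(U-j)\bigr)q.
\]
Thus $Q(U)\le qe^{\Phi(U-j)-\Phi(U)}\le e^{-\Phi(U)}$. This establishes \eqref{aim}, and with it \eqref{i1}.

It remains to deduce \eqref{i2}. Set
\[
 \lambda=1+5C\Delta/\mu, \qquad x=\frac{t}{\lambda\mu}, \qquad b=(\lambda-1)x\le1, \qquad \rho=x(1+b/2).
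\]
The power series of $1-(1-\lambda x)^{1/\lambda}$ in $x$ has non-negative coefficients, and its first two terms sum to $\rho$, so
\begin{equation}\label{rho}
 1-\rho\ge(1-t/\mu)^{1/\lambda}\ge0.
\end{equation}
Retain each of $A_1,\ldots,A_n$ independently with probability $\rho$, and apply \eqref{i1} to the thinned events.
Since $(1+b/2)^2<5/2$, we find that
\[
 \log\E\bigl((1-\rho)^X\bigr)\le-\rho\mu+C\rho^2\Delta=-x\mu\Bigl(1+\frac b2-\frac b5\Bigl(1+\frac b2\Bigr)^2\Bigr)\le-x\mu=-\frac t\lambda.
\]
For $t=\mu$ this gives \eqref{i2} at once. For $t<\mu$, Markov's inequality and \eqref{rho} give
\[
 \log\Pr(X\le\mu-t)\le-\frac t\lambda-\frac{\mu-t}\lambda\log(1-t/\mu)=-\frac{\phi(-t/\mu)\mu}\lambda,
\]
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Write $m_i=\E(Y_i)$ and $m_{ij}=\E(Y_iY_j)$; we may assume that every $m_i>0$. For $u,v\in[0,\infty)^n$ let
\[
 M(u,v)=\sum_i\sum_{j\simeq i}u_iv_jm_{ij}, \qquad D(u,v)=\sum_i\sum_{j\simeq i}u_iv_jm_im_j,
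\]
and let $\psi(u)=\E(e^{-u\cdot Y})$. Note that $M(u,u)-D(u,u)=\Var(u\cdot Y)\ge0$.

Fix $s,\gamma>0$. To remove large degrees we use a quadratic program, in the spirit of Motzkin and Straus~\cite{MS}.
Let $z\in[0,s]^n$ maximize $2\gamma\,z\cdot m-D(z,z)$, and put $y_i=s-z_i$ and $d_i=\sum_{j\simeq i}z_jm_j$.
The $i$th partial derivative of the objective is $2m_i(\gamma-d_i)$, so $d_i\le\gamma$ if $z_i>0$, and $d_i\ge\gamma$ if $y_i>0$.
Hence for any $\theta>0$, with $v=\theta^{1/2}z+\theta^{-1/2}y$, we have $2\gamma\,y\cdot m\le2D(y,z)\le D(v,v)\le M(v,v)$, i.e.,
\begin{equation}\label{lost}
 2\gamma\,y\cdot m\le\theta M(z,z)+2M(y,z)+\theta^{-1}M(y,y).
\end{equation}

To the weights $z$ we apply a version of Suen's inequality, namely
\begin{equation}\label{suen}
 \log\psi(z)\le-z\cdot m+\tfrac12e^{2\gamma}M(z,z).
\end{equation}
To prove this, fix $K>e^{2\gamma}$ and let $u$ maximize
\[
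 F(u)=\log\psi(u)+u\cdot m-\tfrac12KM(u,u)
\]
over $\prod_i[0,z_i]$. Suppose that $u_i>0$ for some $i$.
Let $u^{ij}$ be obtained from $u$ by setting $u_l$ to zero whenever $l\simeq i$ or $l\simeq j$.
Using $e^{-x}\ge1-x$ and then independence,
\begin{align*}
 \E(Y_ie^{-u\cdot Y})&\ge\E\Bigl(Y_i\Bigl(1-\sum_{j\simeq i}u_jY_j\Bigr)e^{-u^{ii}\cdot Y}\Bigr)\\
 &\ge m_i\psi(u^{ii})-\sum_{j\simeq i}u_jm_{ij}\psi(u^{ij}).
\end{align*}
Now $\psi(u^{ii})\ge\psi(u)$. If $u_j>0$, then $F(u^{ij})\le F(u)$ and $M(u^{ij},u^{ij})\le M(u,u)$ give
$\psi(u^{ij})\le e^{d_i+d_j}\psi(u)\le e^{2\gamma}\psi(u)$. Therefore
\[
 \frac{\partial F}{\partial u_i}=-\frac{\E(Y_ie^{-u\cdot Y})}{\psi(u)}+m_i-K\sum_{j\simeq i}u_jm_{ij}
 \le(e^{2\gamma}-K)\sum_{j\simeq i}u_jm_{ij}<0,
\]
contradicting the choice of $u$. So $u=0$ and $F(z)\le F(0)=0$. Letting $K\to e^{2\gamma}$ proves \eqref{suen}.
Since $\E(e^{-sX})\le\psi(z)$, Markov's inequality now gives
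\begin{equation}\label{mark}
 \log\Pr(X\le\mu-t)\le-st+y\cdot m+\tfrac12e^{2\gamma}M(z,z).
\end{equation}

For \eqref{i3} take $\gamma=\theta=1/2$ and $s=t/(4\oD)$. By \eqref{lost}, the last two terms in \eqref{mark} sum to at most
$2M(y+z,y+z)=2s^2\oD$, and the bound follows.

For \eqref{i4} take $s=t/\oD$, $\gamma=(s\Lambda)^{1/3}$ and $\theta=\gamma^2$; there is nothing to prove unless $\gamma<1/6$.
The last two terms in \eqref{lost} sum to at most
\[
 \theta^{-1}M(y,y+z)\le\theta^{-1}s\Lambda\,y\cdot m=\gamma\,y\cdot m,
\]
so $y\cdot m\le\gamma M(z,z)$. Since $M(z,z)\le s^2\oD$ and $e^{2\gamma}\le1+4\gamma$, the right-hand side of \eqref{mark} is at most
$-st+(1+6\gamma)s^2\oD/2$, which gives \eqref{i4}.
\end{proof}

\begin{remark}
Other forms of the inequalities follow from \eqref{i1}. If $\eps=\max_i\Pr(A_i)<1$, then we obtain a bound of the type given in~\cite{BS},
\[
 \Pr(X=0)\le\exp\left(\frac{C\Delta}{1-\eps}\right)\prod_i\bigl(1-\Pr(A_i)\bigr).
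\]
In the setting of Theorem~\ref{th2}, let $\xi_1,\ldots,\xi_n$ be standard exponential random variables, independent of each other and of the $Y_i$.
Applying \eqref{i1} to the events $\{sY_i>\xi_i\}$ shows that, for all $s\ge0$,
\[
 \E(e^{-sX})\le\prod_i\Bigl(\E(e^{-sY_i})+Cs^2\sum_{j\sim i}\E(Y_iY_j)\Bigr).
\]
Both bounds are equalities when $G$ has no edges.
\end{remark}

\begin{remark}\label{r:ex}
The following construction shows that some loss is inevitable when monotonicity is dropped.
Let $2\le m\le k$, and let $(\pi_b)$ be the binomial distribution with parameters $k$ and $1/(2k)$.
Take $r$ families of $k$ events, and choose the numbers $X_1,\ldots,X_r$ of events that hold in the various families as follows.
For each $1\le b<m$, with probability $\pi_b$ all the $X_l$ are equal to $b$. For each $b\ge m$ and each $l$,
with probability $\pi_b$ we have $X_l=b$ and all other counts are zero. With the remaining probability, which is positive in the
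cases below, all counts are zero. Given the counts, choose the events that hold uniformly and independently in each family.
Each family then consists of independent events of probability $1/(2k)$, so the complete $r$-partite graph is a dependency graph.

With $r=m=2$ we have $\mu=1$, $\Delta=2\pi_1$ and $\Pr(X=0)=2\pi_0+\pi_1-1$. As $k\to\infty$,
\[
 \Pr(X=0)\to\tfrac52e^{-1/2}-1=0.516\ldots \hbox{\quad while\quad} e^{-\mu+\Delta/2}\to0.498\ldots.
\]
So the inequality of~\cite{JLR_ineq} fails, although no two of the events are negatively correlated.
In fact this example shows that \eqref{i1} requires $C>0.55$.

For up-sets one also has the stronger bound~\cite{JLR_ineq,RW}
\[
 \log\Pr(X=0)\le-\sum_i\E\left(\frac{I_i}{1+\sum_{j\sim i}I_j}\right).
\]
This does not extend to arbitrary events even up to a constant factor. Indeed, take $k=m$ and $r=(2m)^m/4$.
Then $\Pr(X=0)\ge1/4$, but with probability $1/4$ the events that hold are exactly the $m$ members of one family,
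so the sum on the right is at least $m/4$.
\end{remark}

\begin{remark}
Since our results place no restriction on degrees, the dependencies may themselves be random.
Consider a product of finitely many probability spaces. Suppose that for each $i$ we have a random set $R_i$ of coordinates
such that, for every $S$, the event $A_i\cap\{R_i=S\}$ is determined by the coordinates in $S$.
For instance, $R_i$ could be the set of coordinates examined by an algorithm that decides whether $A_i$ holds.
Replacing each $A_i$ by the disjoint events $A_i\cap\{R_i=S\}$ changes neither $X$ nor $\mu$, and shows that Theorem~\ref{th1} holds with
\[
 \Delta=\sum_i\sum_{j\ne i}\Pr\bigl(A_i\cap A_j\cap\{R_i\cap R_j\ne\emptyset\}\bigr)
\]
in the exponential bounds. This can be small even if every two of the $A_i$ are dependent.
In the same way, consider bond percolation on any finite graph, and let $X=\sum_Kf(K)$, where $f\ge0$ and the sum runs over the vertex sets $K$ of the clusters.
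Taking one summand for each possible $K$, we see that \eqref{i3} holds with $\oD=\E\sum f(K)f(K')$,
the sum being over ordered pairs of clusters that are equal or are joined by an edge of the graph. No bound on the cluster sizes is needed.
\end{remark}

\begin{remark}
We have not determined the best constants, and our value of $C$ is surely far too large. In particular, we do not know whether
\eqref{i2} holds with $\Delta$ in place of $5C\Delta$, or \eqref{i3} with $2$ in place of $8$.
Nor do we know whether the bound $\exp(-\mu+\Delta/2)$ can fail in the usual example, where $G$ is the intersection graph
of sets of coordinates that determine the events.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BS} R.~Boppana and J.~Spencer,
A useful elementary correlation inequality,
\emph{J. Combin. Theory Ser. A} {\bf 50} (1989), 305--307.

\bibitem{Janson} S.~Janson,
Poisson approximation for large deviations,
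\emph{Random Structures Algorithms} {\bf 1} (1990), 221--229.

\bibitem{JansonSuen} S.~Janson,
New versions of Suen's correlation inequality,
\emph{Random Structures Algorithms} {\bf 13} (1998), 467--483.

\bibitem{JLR_ineq} S.~Janson, T.~{\L}uczak and A.~Ruci\'nski,
An exponential bound for the probability of nonexistence of a specified subgraph in a random graph,
in \emph{Random Graphs '87 (Pozna\'n, 1987)}, Wiley, Chichester (1990), 73--87.

\bibitem{JLR_book} S.~Janson, T.~{\L}uczak and A.~Ruci\'nski,
\emph{Random Graphs}, Wiley, New York (2000).

\bibitem{Marton} K.~Marton,
A measure concentration inequality for contracting Markov chains,
\emph{Geom. Funct. Anal.} {\bf 6} (1996), 556--571.

\bibitem{MS} T.S.~Motzkin and E.G.~Straus,
Maxima for graphs and a new proof of a theorem of Tur\'an,
\emph{Canad. J. Math.} {\bf 17} (1965), 533--540.

\bibitem{RW} O.~Riordan and L.~Warnke,
The Janson inequalities for general up-sets,
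\emph{Random Structures Algorithms} {\bf 46} (2015), 391--395.

\bibitem{Shearer} J.B.~Shearer,
On a problem of Spencer,
\emph{Combinatorica} {\bf 5} (1985), 241--245.

\bibitem{Spencer} J.~Spencer,
A useful elementary correlation inequality, II,
\emph{J. Combin. Theory Ser. A} {\bf 84} (1998), 95--98.

\bibitem{Suen} W.-C.S.~Suen,
A correlation inequality and a Poisson limit theorem for nonoverlapping balanced subgraphs of a random graph,
\emph{Random Structures Algorithms} {\bf 1} (1990), 231--242.

\end{thebibliography}

\end{document}
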